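\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\oK}{\overline{K}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Supp}{Supp}
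\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\title{Valuative independence for Calabi--Yau pairs over valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sections of any Weil divisor on a proper log canonical Calabi--Yau pair admit a valuatively independent basis, over any henselian real-valued field of residue characteristic zero. This removes the hypotheses of ampleness, divisibility, and discreteness from a theorem of Blum and Liu. We also show that the statement fails over every other real-valued field. The proof rests on a division theorem of Skoda type and does not use the minimal model program.
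\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The picture of mirror symmetry proposed by Strominger, Yau, and Zaslow \cite{SYZ96} suggests that a degenerating Calabi--Yau (CY) variety behaves in many ways like an algebraic torus. The toric valuations have a counterpart in the essential skeleton \cite{KS06,MN15,NX16}, a distinguished set of valuations of the function field. The monomials are expected to have a counterpart in theta functions such as those of \cite{GHK15}.
\medskip

On a torus, distinct monomials never cancel along a toric valuation. A basis of sections with this property along the whole skeleton is called \emph{valuatively independent}. Such bases were found for Looijenga pairs \cite{Man16}, cluster varieties \cite{CMMM25}, maximally degenerate abelian varieties \cite{Li25}, and the Fermat family of cubic curves \cite{HK26}. Yang Li proved that their existence implies the metric SYZ conjecture \cite{Li26}.
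\medskip

The general existence theorem is due to Blum and Liu \cite[Theorem 1.3]{BL26}. Let $\Bbbk$ be algebraically closed of characteristic zero, let $(X,B)$ be a projective log canonical (lc) CY pair over $\Bbbk(\!(t)\!)$, and let $L$ be an ample line bundle. They prove that $H^0(X,L^{\otimes m})$ has a valuatively independent basis for all sufficiently divisible $m$. They obtain every $m$ if the data come from a DVR essentially of finite type over $\Bbbk$, or if $L$ has a semiample extension to an lc model. Over $\Bbbk$ itself, they treat ample line bundles and the regular functions on the complement of a boundary that supports an ample divisor \cite[Theorems 1.1 and 1.2]{BL26}.
\medskip

We show that no positivity or divisibility is needed in any of these results, and we determine exactly over which fields the resulting statement is true.

\subsection{Main results}
A \emph{valued field} is a field $K$ with a valuation $v_K:K^\times\to\bR$. The valuation may be trivial, discrete, or dense, and $K$ need not be complete. An lc CY pair over $K$ is assumed to be proper and geometrically integral, but not projective. Its essential skeleton $\Sk(X,B)$ is recalled in Section \ref{ss:skeleton}. A basis $(\theta_i)_{i\in I}$ of a $K$-subspace of $K(X)$ is \emph{valuatively independent} if
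\[
v\Big(\sum_i a_i\theta_i\Big)=\min_i v(a_i\theta_i)
\]
for all $v\in\Sk(X,B)$ and all finite sums with $a_i\in K$. Sections of a line bundle may equally be evaluated using a metric, since for each $v$ this shifts all values by one constant.

\subsubsection{Arbitrary divisors}

\begin{thm}\label{t:main}
Let $K$ be a valued field of residue characteristic zero and $(X,B)$ an lc CY pair over $K$. Assume that $K$ is henselian or that $(X,B)$ is klt. Then $H^0(X,D)$ has a valuatively independent basis for every Weil divisor $D$ on $X$.
\end{thm}

For $K=\Bbbk(\!(t)\!)$, this gives \cite[Theorem 1.3]{BL26} with $m=1$ and for every line bundle. The divisor need not be nef, big, or $\bQ$-Cartier, so the theorem applies to each graded piece of the Cox ring. It also applies over the Novikov field, over the field of Puiseux series, and over $k(\!(t)\!)$ for any field $k$ of characteristic zero. When $v_K$ is trivial, the skeleton is the set of lc places, and we obtain \cite[Theorem 1.2]{BL26} without ampleness.

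As in \cite{BL26}, the functions that the basis elements induce on the skeleton are canonical up to constants in $v_K(K^\times)$; see Lemma \ref{l:graded}. Up to such constants, they are also closed under scaling by positive integers; see Proposition \ref{p:scaling}.

\subsubsection{Open CY varieties}

\begin{thm}\label{t:open}
In the setting of Theorem \ref{t:main}, let $U\subset X$ be the complement of a union of components of $B$. Then every valuatively independent basis of $H^0(X,D)$ extends to a valuatively independent basis of $H^0(U,D)$. In particular, $H^0(U,\cO_U)$ has such a basis.
\end{thm}

This extends \cite[Theorem 1.1]{BL26} to open sets that need not be affine.

\subsubsection{Sharpness}

\begin{thm}\label{t:iff}
For a valued field $K$, the following are equivalent.
\begin{enumerate}
\item For every projective lc CY pair $(X,B)$ over $K$ and every line bundle $L$ on $X$, the space $H^0(X,L)$ has a valuatively independent basis.
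\item $K$ is henselian and has residue characteristic zero.
\end{enumerate}
\end{thm}

In positive characteristic, the failure persists under the hypotheses of Blum and Liu.

\begin{thm}\label{t:ample}
Let $\Bbbk$ be algebraically closed of characteristic $p\geq3$. There are a projective lc CY pair $(X,B)$ over $\Bbbk(\!(t)\!)$ and an ample line bundle $L$ such that $H^0(X,L^{\otimes m})$ has no valuatively independent basis for any $m\geq1$.
\end{thm}

Example \ref{e:nef} shows that the CY condition cannot be weakened to the nefness of $-(K_X+B)$. Our counterexamples all have $B\neq0$. They do not decide the case of smooth CY varieties in positive residue characteristic.

\subsection{Sketch of proof}
Suppose that $s=s_1+\cdots+s_k$ in $H^0(X,D)$. We show that, for each large $q$, the section $s$ is also a sum of sections $u_\alpha\in H^0(X,D)$ satisfying
\begin{equation}\label{e:intro}
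q\,v(u_\alpha)\geq v(s)+\sum_j\alpha_jv(s_j)+k\min_jv(s_j)
\end{equation}
on the whole skeleton. Here $\alpha\in\bN^k$ and $|\alpha|=q-k-1$. To prove this, we adjoin $q$-th roots of $s$ and the $s_j$, divide $s^{1-1/q}$ by monomials in the $s_j^{1/q}$, and take a trace. The division uses a vanishing theorem on the target of the map to $\bP^{k-1}$ given by the roots of the $s_j$. This is why $D$ needs no positivity.

If the $s_j$ cancel at some valuation, then by \eqref{e:intro} each $u_\alpha$ inherits a strict gain there, while its loss elsewhere is $O(1/q)$. An exchange argument turns this into a basis that is orthogonal for any given finite subset of the skeleton. We then use Wronskians and the maximum principle to find one finite subset on which orthogonality implies orthogonality everywhere. General valued fields are handled by working with toroidal families over higher dimensional bases.

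\subsection{Relation to earlier work}
The proof in \cite{BL26} uses the minimal model program to build a flat family of CY pairs, and deduces the flatness of a multigraded Rees module. Our proof is independent of theirs. From \cite{BL26} we borrow the associated graded spaces of Section \ref{ss:trop}, their use in extending bases, and the cone construction used for Theorem \ref{t:ample}.

The division step is a form of Skoda's theorem \cite{Sko72}. Its proof by Koszul complexes follows Ein--Lazarsfeld \cite{EL99} and Ein--Popa \cite{EP08}. The definition of the skeleton over a general field is Temkin's \cite{Tem16}. Lemma \ref{l:retract} is a differential version of Berkovich's retraction \cite{Ber99}. For curves, Wronskians of orthogonal bases appear in work of Amini \cite{Ami14}. Theorem \ref{t:ample} relies on Totaro's counterexamples to Kodaira vanishing \cite{Tot19}.
\medskip

\noindent{\bf Structure of the paper.}
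Section \ref{s:prelim} recalls skeleta and orthogonal bases. Section \ref{s:models} describes the skeleton in terms of toroidal models, and Section \ref{s:division} proves the division theorem. Theorems \ref{t:main} and \ref{t:open} are proved in Section \ref{s:valind}, and Theorems \ref{t:iff} and \ref{t:ample} in Section \ref{s:examples}.

\section{Preliminaries}\label{s:prelim}

Throughout, $K$ is a valued field with valuation ring $R$, maximal ideal $\fm$, residue field $\kappa$, and value group $\Gamma$. All valuations are real-valued, and $v(0)=\infty$.

\subsection{Pairs}
An \emph{lc CY pair} over $K$ consists of a proper normal geometrically integral variety $X$ and an effective $\bQ$-divisor $B$ such that $K_X+B\sim_\bQ0$ and $(X,B)$ is lc. We set $n:=\dim X$ and $F:=K(X)$, and regard $H^0(X,D)$ as a subspace of $F$. We fix $m\geq1$ and $\omega\in(\Omega^n_{F/K})^{\otimes m}$ with $\operatorname{div}(\omega)=-mB$. Any two such forms have proportional tensor powers.

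\subsection{Skeleton}\label{ss:skeleton}
Let $z\in(F^\times)^n$ be such that $\dlog z:=\dlog z_1\wedge\cdots\wedge\dlog z_n$ is nonzero. Write $\delta_i:=z_i\partial/\partial z_i$. These are commuting $K$-derivations of $F$. We call a valuation $v$ of $F$ \emph{$z$-stable} if $v(\delta_if)\geq v(f)$ for all $f\in F$ and all $i$.

The \emph{weight} of a valuation $v$ of $F$ is
\begin{equation}\label{e:weight}
\wt(v):=\sup_z\ \tfrac1m\,v\big(\omega/(\dlog z)^{\otimes m}\big)\in\bR\cup\{\infty\}.
\end{equation}

\begin{lem}\label{l:stable}
The supremum in \eqref{e:weight} is attained at $z$ if and only if $v$ is $z$-stable.
\end{lem}

\begin{proof}
For $f\in(F^\times)^n$ we have $\dlog f=\det(\delta_if_j/f_j)\dlog z$. So the supremum is attained at $z$ exactly when $v\geq0$ on all these determinants. This holds if $v$ is $z$-stable. For the converse, let $f$ differ from $z$ in one entry.
\end{proof}

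\begin{defn}
The \emph{essential skeleton} $\Sk(X,B)$ is the set of minimizers of $\wt$ among the valuations of $F$ that extend $v_K$. We write $\LC(X,B)$ for the set obtained in the same way from the trivial valuation of $K$, and put
\[
\Sigma=\Sigma(X,B):=\Sk(X,B)\cup\LC(X,B).
\]
\end{defn}

These sets do not depend on the choice of $\omega$.

\begin{rem}[Relation to literature]
The weight is the additive form of Temkin's K\"ahler seminorm. In residue characteristic zero, it is compared with log discrepancies in \cite[Theorem 8.3.3]{Tem16} for discretely valued fields, and in \cite{MMS18} for trivially valued fields.

To recover the statements of \cite{BL26}, one only needs that the skeleton used there is contained in ours. This can be seen directly. Let $K=\Bbbk(\!(t)\!)$, and let $(Y,\Delta)$ be a log resolution of an lc model, with $\Delta$ reduced and containing the special fiber. A suitable $\omega$ is a regular section of the $m$-th power of the relative log canonical sheaf. It vanishes exactly on the components of $\Delta$ of positive log discrepancy. The log canonical sheaf has local generators $\dlog z$, so $\wt\geq0$. A point of the skeleton in \cite{BL26} is monomial along $\Delta$ and centered where $\omega$ does not vanish. It is $z$-stable because logarithmic vector fields preserve monomial ideals, so it has weight zero. The same argument applies to lc places over $\Bbbk$.
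\end{rem}

\subsection{Orthogonal bases}
Let $V$ be a $K$-vector space of finite dimension $N$. A \emph{norm} on $V$ is a function $v:V\to\bR\cup\{\infty\}$, finite away from $0$, with $v(as)=v_K(a)+v(s)$ and $v(s+s')\geq\min\{v(s),v(s')\}$. A basis $\theta=(\theta_i)$ is \emph{orthogonal} for $v$ if $v(\sum a_i\theta_i)=\min v(a_i\theta_i)$ for all $a_i\in K$. The norm is \emph{diagonalizable} if such a basis exists. Fix an isomorphism $\det:\bigwedge^NV\to K$ and set
\[
d(v):=\sup_\theta\Big(\sum_iv(\theta_i)-v_K(\det\theta)\Big),
\]
where $\theta$ runs over the bases of $V$. For $V\subset F$ and $v\in\LC(X,B)$, these notions refer to the trivial valuation of $K$.

\begin{lem}\label{l:norms}
Let $v$ and $v'$ be diagonalizable norms on $V$.
\begin{enumerate}
\item If $\theta$ is orthogonal for $v$ and $v(\theta'_i-\theta_i)>v(\theta_i)$ for all $i$, then $\theta'$ is orthogonal for $v$.
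\item The restriction of $v$ to a subspace is diagonalizable.
\item The norms $v$ and $v'$ have a common orthogonal basis.
\item A basis attains the supremum $d(v)$ if and only if it is orthogonal for $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) is immediate. For complete $K$, statements (2) and (3) are in \cite[Section 1]{BE21}. The general case follows by extending scalars to the completion and using (1).

For (4), expand the determinant of an arbitrary basis in an orthogonal one. This shows that orthogonal bases attain $d(v)$. Conversely, suppose that $\theta$ attains $d(v)$, and let $s=\sum a_j\theta_j$ with $a_i\neq0$. Comparing $\theta$ with the basis in which $s$ replaces $\theta_i$ gives $v(s)\leq v(a_i\theta_i)$.
\end{proof}

\begin{lem}\label{l:diag}
Assume that $\operatorname{char}\kappa=0$, and let $v$ be a $z$-stable valuation of $F$ extending $v_K$. Then the monomials $z^\beta$ are orthogonal for $v$, and $v$ is diagonalizable on each finite dimensional subspace $V\subset F$.
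\end{lem}

\begin{proof}
Each term of a polynomial in $z$ is obtained from that polynomial by applying an element of $\bQ[\delta_1,\ldots,\delta_n]$. This proves the first claim.

Let $\hK\subset F_1\subset F_2$ be the completions of $K\subset K(z)\subset F$. The finite extension $F_2/F_1$ is defectless by Ostrowski's theorem, so it has an orthogonal basis $(e_j)$. The subspace $W:=\bigoplus_j\hK(z)e_j$ is dense in $F_2$. Its finite dimensional $\hK$-subspaces are diagonalizable, by clearing denominators and using Lemma \ref{l:norms}(2).

The domain $F\otimes_K\hK$ is algebraic over $\hK[z]$, and $\hK[z]$ injects into $F_2$. Hence $V\otimes_K\hK$ injects into $F_2$. All norms on a finite dimensional $\hK$-space are equivalent, so a small perturbation of a basis gives an isometric embedding $V\otimes_K\hK\to W$. Thus $V\otimes_K\hK$ has an orthogonal basis. By Lemma \ref{l:norms}(1), it can be chosen in $V$.
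\end{proof}

\section{Models}\label{s:models}

In Sections \ref{s:models}--\ref{s:valind}, we assume that $\operatorname{char}\kappa=0$ and fix an lc CY pair $(X,B)$ over $K$. We also fix a descent of $(X,B,\omega)$ to a finitely generated subfield of $K$. The symbol $K_0$ denotes a finitely generated subfield of $K$ containing that one, and $F_0\subset F$ denotes the function field of $X_{K_0}$.

\subsection{Definition}

\begin{defn}\label{d:model}
A \emph{model} is a projective surjective morphism $Y\to S$ of smooth integral $\bQ$-varieties, together with reduced snc divisors $\Delta\subset Y$ and $H\subset S$, such that the following hold.
\begin{enumerate}
\item $S$ is affine, $\cO(S)$ is a subring of $R$ with fraction field $K_0$, and the generic fiber comes with a birational morphism to $X_{K_0}$.
\item $\Delta$ contains the preimage of $H$, and the quotient $\Omega^{\log}_{Y/S}$ of $\Omega^1_Y(\log\Delta)$ by the pullback of $\Omega^1_S(\log H)$ is locally free.
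\item The zeros and poles of $\omega$ on the generic fiber lie in $\Delta$.
\end{enumerate}
The model \emph{resolves} $g\in F^\times$ if $g$ is a unit on $Y\setminus\Delta$ and, at each point of $Y$, either $g$ or $g^{-1}$ is regular. A model $Y'\to S'$ \emph{dominates} $Y\to S$ if $\cO(S)\subset\cO(S')$ and the induced map $Y'\dashrightarrow Y$ is a morphism sending $Y'\setminus\Delta'$ into $Y\setminus\Delta$.
\end{defn}

If a model resolves all ratios of $g_1,\ldots,g_k$, then locally on $Y$ one of the $g_j$ divides the others.

\begin{lem}\label{l:exist}
There is a model $Y'\to S'$ such that $\cO(S')$ contains a given finite subset of $R$ and $Y'$ resolves a given finite subset of $F^\times$. It can be chosen to dominate a given model $Y\to S$.
\end{lem}

\begin{proof}
Add generators of $\cO(S)$ to the subset of $R$, and choose $K_0$ so that all the data are defined over it. Choose a morphism $Y_1\to S_1$ of projective $\bQ$-varieties inducing $K_0\subset F_0$. By Chow's lemma and by taking closures of graphs, we may arrange the following. The generic fiber maps to $X_{K_0}$. The variety $Y_1$ maps to a projective closure of $Y$. The given elements of $R$ and $F^\times$ define morphisms from $S_1$ and $Y_1$, respectively, to $\bP^1$.

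Choose a proper closed subset $Z\subset Y_1$ such that $Y_1\setminus Z$ maps into $Y\setminus\Delta$, the given functions are units on $Y_1\setminus Z$, and the generic fiber of $Y_1\setminus Z$ is smooth and contains no zero or pole of $\omega$. By weak toroidalization \cite[Theorem 1.1]{ADK13}, there are smooth projective modifications $Y_2\to Y_1$ and $S_2\to S_1$, with snc boundaries, such that $Y_2\to S_2$ is toroidal and the complement of the boundary of $Y_2$ embeds as an open subset of $Y_1\setminus Z$. A toroidal morphism in characteristic zero satisfies Definition \ref{d:model}(2).

The given elements of $R$ are regular at the center of $v_K$ on $S_2$. Take for $S'$ a small affine neighborhood of that center, and for $Y'$ its preimage. Then $Y'$ maps to $Y$, since $Y\to S$ is proper.
\end{proof}

\subsection{Charts}
Fix a model. A \emph{chart} $(C,z)$ is a nonempty affine open set $C\subset Y$ with units $z_1,\ldots,z_n$ on $C\setminus\Delta$ such that the $\dlog z_i$ form a basis of $\Omega^{\log}_{Y/S}$ on $C$. Charts form a basis for the topology of $Y$. The derivations $\delta_i$ are logarithmic vector fields on $C$, so they preserve $\cO(C)$. They therefore preserve the subrings
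\[
A:=R\cdot\cO(C)\quad\text{and}\quad A_K:=K\cdot\cO(C)
\]
of $F$. Note that $A_K$ is the coordinate ring of the smooth $K$-variety $C_K$.

Let $mG$ be the divisor of $\omega$ as a rational section of $(\det\Omega^{\log}_{Y/S})^{\otimes m}$. On a chart, it is defined by $g_C:=\omega/(\dlog z)^{\otimes m}$. The horizontal part of $G$ is supported on $\Delta$, and its coefficients are log discrepancies of $(X,B)$. Hence $g_C\in A_K$.

Every valuation $v$ of $F$ that is nonnegative on $R$ has a center on $Y$. If the center lies in a chart $(C,z)$, then Lemma \ref{l:stable} gives
\begin{equation}\label{e:wtG}
\wt(v)\geq v(G):=\tfrac1mv(g_C),\quad\text{with equality if and only if $v$ is $z$-stable.}
\end{equation}

\begin{lem}\label{l:retract}
Let $v$ be a valuation of $F$ that extends $v_K$ and is centered on a chart $(C,z)$. Then
\[
\rho v(f):=\inf_{\beta\in\bN^n}v(\delta^\beta f),\qquad f\in A_K,
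\]
defines a $z$-stable valuation of $F$ that extends $v_K$ and is centered on $C$. We have $\rho v\leq v$ on $A_K$, with equality if $v$ is $z$-stable.
\end{lem}

\begin{proof}
The map $f\mapsto\sum_\beta(\delta^\beta f)y^\beta/\beta!$ is a ring homomorphism $A_K\to F[\![y_1,\ldots,y_n]\!]$. The coefficients of each series in its image have values bounded below, because the $\delta_i$ preserve $A$. On such series, $\sum c_\beta y^\beta\mapsto\min_\beta(v(c_\beta)+\varepsilon|\beta|)$ is a valuation for each $\varepsilon>0$. Letting $\varepsilon\to0$ and using $v(\beta!)=0$, we see that $\rho v$ is a valuation. The inequality $\rho v(\delta_if)\geq\rho v(f)$ is clear on $A_K$ and passes to quotients. The remaining claims follow from the formula.
\end{proof}

\begin{lem}\label{l:shilov}
For each chart $(C,z)$, there is a finite set $T_C$ of $z$-stable valuations, extending $v_K$ and centered on $C$, such that the following hold for $0\neq f\in A_K$.
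\begin{enumerate}
\item If $v$ extends $v_K$ and is centered on $C$, then $T_C\neq\emptyset$ and $v(f)\geq\min_{u\in T_C}u(f)\in\bQ\Gamma$.
\item If $u(f)\geq0$ for all $u\in T_C$, then $f$ is integral over $A$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v_K$ is trivial, then $A=A_K$ and we take the trivial valuation. Otherwise, choose $0\neq\pi\in\fm$ and let $\widehat A$ be the $\pi$-adic completion of $A$. If $\widehat A=0$, then $A=A_K$ and we take $T_C=\emptyset$.

In the remaining case, $\widehat A[1/\pi]$ is the algebra of a strictly affinoid domain in the analytification of $C_{\hK}$, so it has pure dimension $n$. We use three standard facts about it.
\begin{itemize}
\item Its spectral norm is the maximum over finitely many points, one above each generic point of its reduction \cite[Proposition 2.4.4]{Ber90}.
\item The nonzero values of that norm, written additively, lie in $\bQ\Gamma$ \cite[Section 6.2.1]{BGR84}.
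\item Elements of spectral norm at most one are integral over $\widehat A$ \cite[Section 6.3.4]{BGR84}.
\end{itemize}
The finitely many points have residual transcendence degree $n$, so they give valuations of $F$. Let $T_C$ be the set of their images under $\rho$. These images lie in the affinoid and satisfy $\rho v\leq v$, so they also compute the spectral norm on $A_K$. This proves (1).

For (2), take an equation $f^e+\sum_{i<e}\widehat c_if^i=0$ with $\widehat c_i\in\widehat A$. If $c_i\in A$ is close enough to $\widehat c_i$, then $h:=f^e+\sum c_if^i\in A[1/\pi]$ maps into $\widehat A$. Since $A/\pi^j=\widehat A/\pi^j$ for all $j$ and neither ring has $\pi$-torsion, $h\in A$. So $f$ is integral over $A$.
\end{proof}

\subsection{Effective models}
Cover a model by finitely many charts. By \eqref{e:wtG} and Lemma \ref{l:shilov}(1), the minimum of $\wt$ over the valuations extending $v_K$ is attained on $\bigcup_CT_C$ and lies in $\bQ\Gamma$. We replace $\omega$ by a scalar multiple of a tensor power, and enlarge its field of definition, so that \emph{this minimum is zero}. For the trivial valuation of $K$, the corresponding minimum is automatically zero. We call a model \emph{effective} if $G\geq0$.

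\begin{prop}\label{p:effective}
\leavevmode
\begin{enumerate}
\item The model in Lemma \ref{l:exist} can be chosen to be effective.
\item Let $v$ be a valuation of $F$ that extends $v_K$ or is trivial on $K$. Suppose that $v$ is centered on a chart $(C,z)$ of an effective model. Then $v\in\Sigma$ if and only if $v$ is $z$-stable and its center is not in $\Supp G$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a model $Y$ with the properties required in Lemma \ref{l:exist}, and cover it by finitely many charts $(C,z)$. For $u\in T_C$ we have $u(g_C)=m\wt(u)\geq0$. So $g_C$ is integral over $R\cdot\cO(C)$. The integral equations involve finitely many elements of $R$. Choose a model $Y'\to S'$ dominating $Y$ such that $\cO(S')$ contains these elements. On the preimage of $C$, the function $g_C$ is regular by normality, and $\dlog z$ is a regular section of $\det\Omega^{\log}_{Y'/S'}$. Thus $Y'$ is effective, which proves (1). Statement (2) follows from \eqref{e:wtG}.
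\end{proof}

By Lemma \ref{l:diag}, each $v\in\Sigma$ is therefore diagonalizable on finite dimensional subspaces of $F$.

\begin{lem}\label{l:basechange}
If $K'/K$ is an algebraic extension of valued fields, then restriction maps $\Sk(X_{K'},B_{K'})$ onto $\Sk(X,B)$. The same holds for $\LC$.
\end{lem}

\begin{proof}
An effective model for $X$ is also a model for $X_{K'}$ with $G\geq0$, so weights over $K'$ are nonnegative. Let $v\in\Sk(X,B)$. The extensions of $v_K$ to $\oK$ are conjugate, so $v$ has an extension $v'$ to $K'(X)$ that induces $v_{K'}$. For a chart containing the center of $v$, the valuation $\rho v'$ is stable and extends $\rho v=v$. It has weight zero by \eqref{e:wtG}. Hence the minimal weight over $K'$ is zero, and $v$ lifts to the skeleton. Conversely, the conditions in Proposition \ref{p:effective}(2) are preserved by restriction. For $\LC$, use the trivial valuations of $K$ and $K'$.
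\end{proof}

\subsection{Test sets}
We call $\psi:\Sigma\to\bR$ a \emph{model function} if some model has a finite open cover $(C_i)$ with the following property: for each $i$, there are finitely many $g_{ij}\in F^\times$ such that $\psi(v)=\min_jv(g_{ij})$ whenever $v$ is centered on $C_i$.

\begin{prop}\label{p:test}
Let $\psi$ be a model function and $W\subset F$ a finite dimensional subspace. There is a finite set $T\subset\Sigma$ such that, for $f\in W$,
\[
v(f)\geq\psi(v)\text{ for all }v\in T\quad\Longrightarrow\quad v(f)\geq\psi(v)\text{ for all }v\in\Sigma.
\]
If $(X,B)$ is klt, we can take $T\subset\Sk(X,B)$.
\end{prop}

\begin{proof}
Choose an effective model $Y$ that dominates the model defining $\psi$ and resolves a basis of $W$, the $g_{ij}$, and their ratios. Cover $Y\setminus\Supp G$ by finitely many charts $C\subset Y\setminus\Supp G$, so small that $\psi(v)=v(g)$ on each of them for a single $g=g_{ij}$.

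Let $T$ consist of the sets $T_C$ and of the valuations $\ord_P$, where $P$ is a component of $\Delta_K\cap C_K$. The $\delta_i$ preserve the ideal of $P$, so $T\subset\Sigma$ by Proposition \ref{p:effective}. Each such $P$ has log discrepancy zero, so none occurs in the klt case.

Suppose that $f\in W$ satisfies the inequality on $T$. The function $f/g$ is regular on $C_K\setminus\Delta_K$ and along each $P$. Hence $f/g\in A_K$. By Lemma \ref{l:shilov}(2), it is integral over $A$. Thus $v(f)\geq v(g)$ for every $v\in\Sigma$ centered on $C$. Every $v\in\Sigma$ is centered on one of these charts.
\end{proof}

\section{Division}\label{s:division}

We use the following vanishing theorem. It is due to Koll\'ar \cite{Kol86} when $\Delta'=0$, and to Ambro \cite{Amb03} and Fujino in general.

\begin{thm}[{\cite[Theorem 6.3(ii)]{Fuj11}}]\label{t:vanishing}
Let $Y'$ be a smooth variety in characteristic zero that is projective over an affine variety $S$. Let $\Delta'$ be a reduced snc divisor on $Y'$ and $g:Y'\to\bP^{k-1}_S$ an $S$-morphism. Then $\cF:=g_*\omega_{Y'}(\Delta')$ satisfies $H^j(\bP^{k-1}_S,\cF(i))=0$ for all $i,j>0$.
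\end{thm}

Tensor the Koszul complex of the homogeneous coordinates with $\cF(i+1)$. It remains exact, since it is locally split. For $i\geq k$, the groups $H^j(\cF(i-j))$ vanish for $1\leq j\leq k-1$. Hence multiplication by the coordinates gives a surjection
\begin{equation}\label{e:koszul}
H^0(\cF(i))^{\oplus k}\twoheadrightarrow H^0(\cF(i+1))\qquad\text{for }i\geq k.
\end{equation}

\begin{thm}\label{t:division}
Let $s,s_1,\ldots,s_k\in F^\times$ satisfy $s^l=s_1+\cdots+s_k$ for some $l\geq1$. Fix integers $a$ and $q$ with $0\leq a\leq q-k$. For $\alpha\in\bN^k$ with $|\alpha|=q-a-k$ and a valuation $v$, set
\[
\Theta_\alpha(v):=\frac aq\,v(s)+\frac1{lq}\Big(\sum_j\alpha_jv(s_j)+k\min_jv(s_j)\Big).
\]
Then $s=\sum_\alpha u_\alpha$ for elements $u_\alpha\in F$ with the following properties.
\begin{enumerate}
\item $v(u_\alpha)\geq\Theta_\alpha(v)$ for every $v\in\Sigma$.
\item If $P\subset X$ is a prime divisor with coefficient $b_P$ in $B$, then
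\[
\ord_P(u_\alpha)\geq\Theta_\alpha(\ord_P)-(1-b_P),
\]
and the inequality is strict when $b_P<1$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose an effective model $Y\to S$ that resolves $s$, the $s_j$, and the $s_i/s_j$. Shrink $S$ around the center of $v_K$ so that $\omega_S(H)$ has a generator $\eta_S$. Then $\Omega:=\omega\otimes\eta_S^{\otimes m}$ is a regular section of $\omega_Y(\Delta)^{\otimes m}$ with divisor $mG$.

For a prime divisor $P\subset Y$, put $\lambda(P):=1+\frac1m\ord_P(\Omega)$, where the order is taken in $\omega_Y^{\otimes m}$. Then $\lambda(P)\geq0$. If $P\not\subset\Supp G$, then $\lambda(P)=0$ for $P\subset\Delta$ and $\lambda(P)=1$ otherwise.
\medskip

\emph{Step 1: We pass to a cover.}
Choose a finite Galois extension $F'/F_0$ containing roots
\[
\tau:=s^{1/q},\qquad\sigma_j:=s_j^{1/(lq)},
\]
and over which $\Omega=\eta^{\otimes m}$ for a rational top form $\eta$. Let $Y'\to Y$ be a projective morphism from a smooth variety with function field $F'$, such that the preimage of $\Delta$ has snc support. The form $\eta$ has at most simple poles, all lying over $\Delta$. Let $\Delta'$ be its polar divisor, which is reduced and snc.

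Locally on $Y$, some $s_j$ divides all the $s_i$, and hence divides $s^l$. Since $Y'$ is normal, $\sigma_j$ then divides $\tau$ and all the $\sigma_i$. Thus the $\sigma_i$ generate an invertible subsheaf $\cM\subset F'$, and $\tau\in H^0(Y',\cM)$. They define an $S$-morphism $g:Y'\to\bP^{k-1}_S$ with $g^*\cO(1)=\cM$.
\medskip

\emph{Step 2: We divide.}
The form $\tau^{q-a}\eta$ is a section of $\omega_{Y'}(\Delta')\otimes\cM^{q-a}$. By repeated use of \eqref{e:koszul},
\[
\tau^{q-a}=\sum_{|\alpha|=q-a-k}\sigma^\alpha h_\alpha,\qquad\text{where }h_\alpha\in F'\text{ and }h_\alpha\eta\in H^0(Y',\omega_{Y'}(\Delta')\otimes\cM^k).
\]
Set
\[
u_\alpha:=\frac1{[F':F_0]}\Tr_{F'/F_0}(\tau^a\sigma^\alpha h_\alpha)\in F_0.
\]
Then $\sum_\alpha u_\alpha=s$.
\medskip

\emph{Step 3: We estimate along the divisors of $Y$.}
Let $P\subset Y$ be a prime divisor. Each extension of $\ord_P$ to $F'$ has the form $e^{-1}\ord_{P'}$ for a prime divisor $P'\subset Y'$. The ramification formula gives $1+\ord_{P'}(\eta)=e\lambda(P)$. In particular, $P'\subset\Delta'$ if and only if $\lambda(P)=0$. It follows that
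\[
\ord_{P'}(h_\alpha)\geq k\min_j\ord_{P'}(\sigma_j)-e\lambda(P),
\]
with strict inequality if $\lambda(P)>0$. This holds for every extension of $\ord_P$, so it bounds every conjugate of $\tau^a\sigma^\alpha h_\alpha$. We obtain
\begin{equation}\label{e:divest}
\ord_P(u_\alpha)\geq\Theta_\alpha(\ord_P)-\lambda(P),\quad\text{with strict inequality if }\lambda(P)>0.
\end{equation}

\emph{Step 4: We deduce (1) and (2).}
Let $v\in\Sigma$ have center $y\in Y$. Then $y\notin\Supp G$. We claim that $\ord_P(u_\alpha)\geq\Theta_\alpha(\ord_P)$ for each prime divisor $P$ through $y$. If $P\subset\Delta$, this is \eqref{e:divest}. Otherwise $\Theta_\alpha(\ord_P)=0$, and \eqref{e:divest} gives $\ord_P(u_\alpha)>-1$. This proves the claim. If $s_i$ divides the other $s_j$ at $y$, then
\[
u_\alpha^{lq}\Big/\Big(s^{la}s_i^k\prod_js_j^{\alpha_j}\Big)
\]
is therefore regular at $y$. Applying $v$ gives (1).

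If a prime divisor $P\subset X$ lies over a prime divisor of $X_{K_0}$, then $\ord_P$ restricts to the order along a divisor of $Y$ with $\lambda=1-b_P$. In this case (2) is \eqref{e:divest}. Otherwise $\ord_P$ is trivial on $F_0$ and $b_P=0$, so (2) is clear.
\end{proof}

\begin{cor}\label{c:sections}
In Theorem \ref{t:division}, if $s\in H^0(X,D)$ and $s_1,\ldots,s_k\in H^0(X,lD)$ for a Weil divisor $D$, then every $u_\alpha$ lies in $H^0(X,D)$.
\end{cor}

\begin{proof}
Let $d_P$ be the coefficient of $P$ in $D$. Then $\Theta_\alpha(\ord_P)\geq-d_P$. Since $b_P\geq0$, part (2) of the theorem gives $\ord_P(u_\alpha)>-d_P-1$.
\end{proof}

\section{Valuative independence}\label{s:valind}

Fix a Weil divisor $D$ on $X$, and set $V:=H^0(X,D)$ and $N:=\dim_KV$.

\subsection{Finite sets of valuations}

\begin{prop}\label{p:finite}
For each finite subset of $\Sigma$, there is a basis of $V$ that is orthogonal for all of its elements.
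\end{prop}

\begin{proof}
We begin with the trivial valuation and add the others one at a time, taking first those that are trivial on $K$. So let $\theta$ be a basis that is orthogonal for a nonempty finite set $T\subset\Sigma$, and let $w$ be the next valuation. For $v\in T$, put $e_v:=0$ if $v$ is trivial on $K$, and $e_v:=1$ otherwise. By our ordering, $v|_K=e_v\cdot w|_K$.

Let $\cB$ be the set of bases $(s_i)$ that are orthogonal for $T$ and satisfy $v(s_i)=v(\theta_i)$ for all $i$ and all $v\in T$. Consider the function
\[
\Phi(s_1,\ldots,s_N):=\sum_iw(s_i)-w(\det(s_1,\ldots,s_N)).
\]

\emph{Step 1: $\Phi$ attains a maximum on $\cB$.}
Let
\[
M_i:=\{s\in V\mid v(s)\geq v(\theta_i)\text{ for all }v\in T\}.
\]
The conditions with $e_v=0$ cut out a subspace $V_i$. The other conditions, if there are any, say that the norm $\nu_i:=\min_{e_v=1}(v-v(\theta_i))$ is nonnegative. The basis $\theta$ is orthogonal for $\nu_i$. By Lemma \ref{l:norms}, there is a basis $(f_{ij})_j$ of $V_i$ that is orthogonal for both $w$ and $\nu_i$.

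Given $(s_i)\in\cB$, expand each $s_i$ in the basis $(f_{ij})_j$. Each term lies in $M_i$ and has $w$-value at least $w(s_i)$. By multilinearity, we can choose a term $s'_i$ of each $s_i$ such that $w(\det(s'_i))\leq w(\det(s_i))$. Then $(s'_i)$ is a basis and $\Phi((s'_i))\geq\Phi((s_i))$. For $v\in T$, we have $v(s'_i)\geq v(s_i)$ and $v(\det(s'_i))\leq v(\det(s_i))$. By Lemma \ref{l:norms}(4), these are equalities and $(s'_i)\in\cB$. Since $\Phi$ is invariant under scaling the basis vectors, it takes finitely many values on bases of this form. This completes Step 1.
\medskip

We now assume that $\theta$ maximizes $\Phi$ on $\cB$. Suppose for a contradiction that $\theta$ is not orthogonal for $w$. Define vectors $p_i\in\bR^T$ by
\[
p_i(v):=v(\theta_i)-e_vw(\theta_i).
\]
They do not change when $\theta_i$ is scaled. We order $\bR^T$ coordinatewise, and write $\langle p\rangle$ for the sum of the coordinates of $p$.

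A \emph{cancellation} is a nonempty sum $s=\sum_{i\in I}s_i$, with $s_i\in K^\times\theta_i$, such that the $w(s_i)$ have a common value $c$ and $w(s)>c$. Cancellations exist because $\theta$ is not orthogonal for $w$. Choose one for which $\mu:=\min_{i\in I}\langle p_i\rangle$ is as large as possible. Renumber so that $1\in I$ and $\langle p_1\rangle=\mu$.
\medskip

\emph{Step 2: There is a cancellation, with index set $J$, such that $p_j\geq p_1$ for all $j\in J$.}
Apply Theorem \ref{t:division} to $s=\sum_{i\in I}s_i$, with $l=a=1$ and $q$ large. We get $s=\sum_\alpha u_\alpha$, where $u_\alpha\in V$ by Corollary \ref{c:sections}. The $\theta_1$-components of the $u_\alpha$ add up to $s_1$. So we can choose $u=u_\alpha$ whose expansion $u=\sum_ju_j$, with $u_j\in K\theta_j$, satisfies $w(u_1)\leq c$.

Let $p:=\sum_{i\in I}(\alpha_i/|\alpha|)p_i$. Since $v(s_i)=p_i(v)+e_vc$, Theorem \ref{t:division}(1) gives
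\[
w(u)\geq c+\frac{w(s)-c}q>c
\qquad\text{and}\qquad
v(u)\geq p(v)+e_vc-\frac{C}q\quad\text{for }v\in T,
\]
where $C\geq0$ is independent of $q$ and $\alpha$. The basis $\theta$ is orthogonal for $T$. Hence, for each $j$ with $w(u_j)\leq c$,
\begin{equation}\label{e:pj}
p_j(v)=v(u_j)-e_vw(u_j)\geq v(u)-e_vc\geq p(v)-C/q.
\end{equation}
Taking $j=1$, we see that each coordinate of $p-p_1$ is at most $C/q$. The sum of these coordinates is nonnegative, because $\langle p\rangle\geq\mu$. Therefore each of them is at least $-|T|C/q$. Now \eqref{e:pj} gives
\[
p_j(v)\geq p_1(v)-(|T|+1)C/q
\]
whenever $w(u_j)\leq c$. The finitely many numbers $p_j(v)$ do not depend on $q$. So if $q$ is large enough, then $p_j\geq p_1$ whenever $w(u_j)\leq c$.

Let $J$ be the set of indices that minimize $w(u_j)$. This minimum is at most $c$, while $w(u)>c$. Hence $u':=\sum_{j\in J}u_j$ is a cancellation of the required kind.
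\medskip

\emph{Step 3: We exchange a basis vector.}
By the maximality of $\mu$, some $i\in J$ has $\langle p_i\rangle\leq\mu$. Since $p_i\geq p_1$, this forces $p_i=p_1$. Therefore $v(u_j)\geq v(u_i)$ for all $j\in J$ and $v\in T$, and so $v(u')=v(u_i)$.

Write $u_i=b\theta_i$, and replace $\theta_i$ by $u'/b$. This changes neither the determinant nor the values at $T$, so the new basis is in $\cB$ by Lemma \ref{l:norms}(4). But $w(u'/b)>w(\theta_i)$, which contradicts the maximality of $\Phi$.
\end{proof}

\subsection{Wronskians}
For $v\in\Sigma$, write $d(v)$ for $d(v|_V)$.

\begin{lem}\label{l:wronskian}
If $K$ is algebraically closed, then $d:\Sigma\to\bR$ is a model function.
\end{lem}

\begin{proof}
Let $(C,z)$ be a chart of an effective model. For a basis $\theta$ and a tuple $\boldsymbol\beta=(\beta_1,\ldots,\beta_N)$ of elements of $\bN^n$ with $|\beta_i|<N$, the function
\[
W_{\boldsymbol\beta}:=\det(\delta^{\beta_i}\theta_j)_{i,j}/\det\theta\in F
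\]
is independent of $\theta$. It suffices to show that $d(v)=\min_{\boldsymbol\beta}v(W_{\boldsymbol\beta})$ for each $v\in\Sigma$ centered on $C$. Choose $\theta$ orthogonal for $v$. Since $v$ is $z$-stable,
\begin{equation}\label{e:wr}
v\big(\det(\delta^{\beta_i}\theta_j)\big)\geq\sum_jv(\theta_j).
\end{equation}
We must show that equality holds for some $\boldsymbol\beta$.

Let $\bK\subset\bF$ be the fraction fields of the graded rings $\gr_vK\subset\gr_vF$, and let $\bar f$ denote the initial form of $f$. The $\delta_i$ induce commuting derivations $\bar\delta_i$ of degree zero on $\gr_vF$, and these extend to $\bF$. By Lemma \ref{l:diag}, the $\bar z_i$ form a transcendence basis of $\bF/\bK$, and $\bar\delta_i=\bar z_i\partial/\partial\bar z_i$. So the common kernel of the $\bar\delta_i$ is the algebraic closure of $\bK$ in $\bF$.

We check that this kernel is $\bK$. Let $\widetilde K\subset\widetilde F$ be the residue fields for $v$. Since $K$ is algebraically closed, so is $\widetilde K$, and the finitely generated group $v(F^\times)/v(K^\times)$ is free, say of rank $r$. Thus
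\[
\gr_vF\cong\gr_vK\otimes_{\widetilde K}\widetilde F[\bZ^r],
\]
which shows that $\bF/\bK$ is a regular extension.

Orthogonality means that the $\bar\theta_j$ are linearly independent over $\bK$. In a field with commuting derivations, $N$ elements that are linearly independent over the constants have a nonzero generalized Wronskian with orders $|\beta_i|<N$ \cite[Chapter II, Section 1]{Kol73}. So $\det(\bar\delta^{\beta_i}\bar\theta_j)\neq0$ for some $\boldsymbol\beta$, which gives equality in \eqref{e:wr}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
We construct a basis that is orthogonal for all of $\Sigma$. For a basis $\theta$, set
\[
f_\theta:=\theta_1\cdots\theta_N/\det\theta\in H^0(X,ND).
\]
By Lemma \ref{l:norms}(4), $\theta$ is orthogonal for $v\in\Sigma$ if and only if $v(f_\theta)\geq d(v)$.
\medskip

\emph{Case 1: $K$ is algebraically closed.}
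By Lemma \ref{l:wronskian}, we may apply Proposition \ref{p:test} to $\psi=d$ and $W=H^0(X,ND)$. Let $T$ be the resulting finite set. Proposition \ref{p:finite} gives a basis $\theta$ that is orthogonal for $T$. The inequality $v(f_\theta)\geq d(v)$ holds on $T$, and hence on $\Sigma$.
\medskip

\emph{Case 2: $K$ is henselian.}
Let $\Sigma':=\Sigma(X_{\oK},B_{\oK})$. It is Galois stable because $K$ is henselian, and it maps onto $\Sigma$ by Lemma \ref{l:basechange}. By Case 1, there is a basis $\theta'$ of $V\otimes_K\oK$ that is orthogonal for $\Sigma'$. We may assume that $\det\theta'=1$. The basis is defined over a finite Galois extension $K'/K$.

Let $v'\in\Sigma'$ restrict to $v\in\Sigma$. Consider the norm $\nu:=\min_\sigma v'\circ\sigma$ on $V\otimes_KK'$, where $\sigma$ runs over $\operatorname{Gal}(K'/K)$. It extends $v|_V$, and $\theta'$ is orthogonal for it.

We claim that a $v$-orthogonal basis $\theta$ of $V$ is also orthogonal for $\nu$. Let $s=\sum a_j\theta_j$ with $a_j\in K'$ and $a_i\neq0$. The average of the conjugates of $s/a_i$ lies in $V$, has $\theta_i$-coefficient $1$, and has value at least $\nu(s/a_i)$. Here we use $\operatorname{char}\kappa=0$. Hence $v(\theta_i)\geq\nu(s/a_i)$, which proves the claim. Computing $d(\nu)$ in the two bases gives
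\[
d(v)=\sum_i\min_\sigma v'(\sigma\theta'_i)=\min_{\sigma_1,\ldots,\sigma_N}v'\Big(\prod_i\sigma_i\theta'_i\Big).
\]
The right side is a model function on $\Sigma'$. Apply Proposition \ref{p:test} to it over $\oK$, with $W=H^0(X,ND)\otimes_K\oK$, and let $T\subset\Sigma$ be the image of the resulting finite set. Every basis of $V$ that is orthogonal for $T$ is then orthogonal for $\Sigma$. Such a basis exists by Proposition \ref{p:finite}.
\medskip

\emph{Case 3: $(X,B)$ is klt.}
Apply Case 2 over the henselization $K^h$. By the last sentence of Proposition \ref{p:test}, we can take the finite set $T$ inside $\Sk(X_{K^h},B_{K^h})$. Since $v_K$ is real-valued, $K$ is dense in $K^h$. By Lemma \ref{l:norms}(1), a basis of $V\otimes_KK^h$ that is orthogonal for $T$ can be perturbed to one that lies in $V$. This basis is orthogonal for $\Sigma(X_{K^h},B_{K^h})$, and hence for $\Sigma$ by Lemma \ref{l:basechange}.
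\end{proof}

\subsection{Tropicalization}\label{ss:trop}
We keep the hypotheses of Theorem \ref{t:main} for the rest of this section. For $s\in F$, let $s^\trop$ be the function $v\mapsto v(s)$ on $\Sk(X,B)$. For functions on the skeleton, write $\psi\succ\varphi$ if $\psi\geq\varphi$ and $\psi\neq\varphi$.

Given $\varphi:\Sk(X,B)\to\bR$, let $\gr^\varphi V$ be the quotient of $\{s\in V\mid s^\trop\geq\varphi\}$ by the subgroup generated by the $s$ with $s^\trop\succ\varphi$. It is a $\kappa$-vector space. Fix a set $\cP$ of representatives for the real functions on the skeleton modulo constants in $\Gamma$. Every nonzero section can be scaled so that its tropicalization lies in $\cP$.

\begin{lem}\label{l:graded}
Let $(s_i)$ be a family in $V$ with $s_i^\trop\in\cP$ for all $i$. It is a valuatively independent basis if and only if, for each $\varphi\in\cP$, the $s_i$ with $s_i^\trop=\varphi$ give a basis of $\gr^\varphi V$.

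In particular, the multiset of tropicalizations of a valuatively independent basis is independent of the basis, modulo constants in $\Gamma$.
\end{lem}

\begin{proof}
Let $\theta$ be a valuatively independent basis with $\varphi_i:=\theta_i^\trop\in\cP$. A sum $\sum a_i\theta_i$ has tropicalization $\geq\varphi$ exactly when each term does. It maps to zero in $\gr^\varphi V$ exactly when each term has tropicalization $\succ\varphi$. This proves necessity.

Conversely, suppose that $(s_i)$ satisfies the condition. Comparing with $\theta$, we can number it so that $s_i^\trop=\varphi_i$ for $1\leq i\leq N$. Write $s_i=\sum a_{ij}\theta_j$, so that $v_K(a_{ij})+\varphi_j\geq\varphi_i$. For a permutation $\pi$, adding these inequalities gives $v_K(\prod_ia_{i\pi(i)})\geq0$. Equality is possible only if $\varphi_{\pi(i)}=\varphi_i$ for all $i$. Hence, modulo $\fm$, the determinant of $(a_{ij})$ is the product of the determinants of its diagonal blocks indexed by $\cP$. These are units by hypothesis. Now apply Lemma \ref{l:norms}(4).
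\end{proof}

\begin{prop}\label{p:scaling}
Let $(\theta_i)$ and $(\theta'_j)$ be valuatively independent bases of $H^0(X,D)$ and $H^0(X,lD)$, where $l\geq1$. For each $i$, there is a $j$ such that $l\theta_i^\trop-(\theta'_j)^\trop$ is a constant in $\Gamma$.
\end{prop}

\begin{proof}
Write $\theta_i^l=s_1+\cdots+s_k$, where the terms are nonzero multiples of distinct $\theta'_j$. Each term has tropicalization $\geq l\theta_i^\trop$. Suppose that equality holds for none of them. Apply Theorem \ref{t:division} and Corollary \ref{c:sections} with $a=0$ and $q=k+1$. This writes $\theta_i$ as a sum of elements of $V$ with tropicalizations $\succ\theta_i^\trop$, which contradicts Lemma \ref{l:graded}.
\end{proof}

\subsection{Open CY varieties}

\begin{proof}[Proof of Theorem \ref{t:open}]
Let $E$ be the reduced divisor $X\setminus U$. Then $H^0(U,D)$ is the increasing union of the spaces $H^0(X,D+jE)$. By induction, it suffices to extend a valuatively independent basis of $V=H^0(X,D)$ to one of $V':=H^0(X,D+E)$. By Lemma \ref{l:graded}, it is enough to show that $\gr^\varphi V\to\gr^\varphi V'$ is injective for every $\varphi$.

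Let $0\neq s\in V$ satisfy $s^\trop\geq\varphi$. Suppose that $s=s_1+\cdots+s_k$ with $0\neq s_j\in V'$ and $s_j^\trop\succ\varphi$. Apply Theorem \ref{t:division} with $l=1$ and $a=q-k-1$. This gives $s=\sum u_\alpha$, with $u_\alpha\in V'$ by Corollary \ref{c:sections}. Since $|\alpha|=1$, part (1) of the theorem gives $u_\alpha^\trop\succ\varphi$.

Let $P$ be a component of $E$. Then $b_P>0$, and $\Theta_\alpha(\ord_P)$ tends to $\ord_P(s)$ as $q\to\infty$. For large $q$, part (2) of the theorem gives $\ord_P(u_\alpha)>\ord_P(s)-1$. Thus $u_\alpha\in V$, and $s$ is zero in $\gr^\varphi V$.
\end{proof}

\section{Examples}\label{s:examples}

In this section, the residue characteristic is arbitrary. We use the following obstruction. Let $\theta$ be a basis of a $K$-vector space, and let $W_1,W_2,W_3$ be submodules of the form $\bigoplus_jI_j\theta_j$, where the $I_j$ are $R$-submodules of $K$. The $R$-submodules of $K$ are totally ordered by inclusion, so
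\begin{equation}\label{e:dist}
W_3\cap(W_1+W_2)=(W_3\cap W_1)+(W_3\cap W_2).
\end{equation}

\subsection{Non-henselian fields}

\begin{prop}\label{p:nonhensel}
If $K$ has residue characteristic zero and is not henselian, then condition (1) of Theorem \ref{t:iff} fails.
\end{prop}

\begin{proof}
Choose a finite extension $K'/K$ to which $v_K$ has more than one extension. Let $X:=\Proj\Sym_K(K')$, so that $H^0(X,\cO(1))=K'$. The idempotents $e_\sigma$ of $K'\otimes_K\oK$, indexed by the embeddings $\sigma:K'\to\oK$, are homogeneous coordinates on $X_{\oK}$. The toric boundary $\{\prod e_\sigma=0\}$ descends to a divisor $B$, and $(X,B)$ is an lc CY pair.

Fix an extension $\bar v$ of $v_K$ to $\oK$. The monomial valuations in the $e_\sigma$ lie in the skeleton over $\oK$. By Lemma \ref{l:basechange}, a valuatively independent basis of $K'$ is orthogonal for all the norms
\[
a\longmapsto\min_\sigma\big(\bar v(\sigma a)+\lambda_\sigma\big),\qquad\lambda_\sigma\in\bR.
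\]
Letting all but one of the $\lambda_\sigma$ tend to infinity, we see that the basis is orthogonal for a single extension of $v_K$ to $K'$. The ramification index and residue degree of that extension then satisfy $ef\geq[K':K]$. This contradicts the fundamental inequality $\sum e_if_i\leq[K':K]$.
\end{proof}

\subsection{Positive residue characteristic}

\begin{prop}\label{p:charp}
If $K$ has residue characteristic $p>0$, then condition (1) of Theorem \ref{t:iff} fails.
\end{prop}

\begin{proof}
\emph{Step 1: We construct the pair.}
There is an abelian scheme over $\bZ_{(p)}$ with a section that has order $p$ in each fiber. For $p=2$, take the elliptic curve $y^2+xy=x^3+x$, of discriminant $-63$, with the point $(0,0)$. For odd $p$, take the Jacobian of $y^2+(x+1)y=x^p$ with the class of $(0,0)-\infty$. This curve has genus $(p-1)/2$ and good reduction, because $4x^p+(x+1)^2$ is separable modulo $p$. The divisor of $y$ is $p((0,0)-\infty)$. Let $J$ be the base change of this abelian scheme to $R$.

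Set $\Lambda:=R[\zeta]/(1+\zeta+\cdots+\zeta^{p-1})$ and $M:=\Lambda^4$. The automorphism
\[
\gamma(a_0,a_1,a_2,a_3):=(\zeta a_0+a_1+a_2+a_3,\,a_1,a_2,a_3)
\]
of $M$ has order $p$. Together with translation by the chosen section, it defines a free action of $\bZ/p$ on $J\times_R\Proj\Sym_RM$. Let $\widetilde X\to X$ be the generic fiber of the finite \'etale quotient map. The bundle $\cO(1)$ descends to a line bundle $L$ on $X$, and
\[
V:=H^0(X,L)=\{a\in M\otimes_RK\mid(1-\zeta)a_0=a_1+a_2+a_3\}.
\]

The basis $1,\zeta,\ldots,\zeta^{p-2}$ of each copy of $\Lambda$ gives homogeneous coordinates. Let $z$ be the corresponding torus coordinates. Let $\eta$ generate the invariant top forms on $J/R$, and set
\[
\omega_0:=\eta\wedge\dlog z,\qquad\omega:=\bigotimes_{j=0}^{p-1}(\gamma^j)^*\omega_0.
\]
The divisor $-\frac1p\operatorname{div}(\omega)$ is an average of reduced snc divisors, so it is an lc boundary. The form $\omega$ descends to $X$ and defines a projective lc CY pair $(X,B)$.
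\medskip

\emph{Step 2: We find four points of the skeleton.}
For $b\in\Lambda\otimes_RK$, let $o(b)$ be the least value of $v_K$ on its coordinates. Define norms on $M\otimes_RK$ by
\[
\nu_0(a):=\min_jo(a_j),\qquad\nu_i(a):=\min\{o(a_i),\,\nu_0(a)+1\}\quad(i=1,2,3).
\]
They are diagonal in our coordinates. They are $\gamma$-invariant, because $\gamma$ preserves $\nu_0$ and the entries $a_1,a_2,a_3$. The generic point of the special fiber of $J$ defines a valuation of $K(J)$. Let $\tilde v_i$ be its monomial extension to $K(\widetilde X)$ with the weights of $\nu_i$. It is $\gamma$-invariant as well.

Locally on $J$, the form $\eta$ is a unit times $\dlog x$, where the $x_j$ are invertible \'etale coordinates. Hence $\omega_0$ has nonnegative weight at every valuation extending $v_K$. Its weight at $\tilde v_i$ is zero, since $\tilde v_i$ is $(x,z)$-stable. The weight of $\omega$ is the average of the weights of the $(\gamma^j)^*\omega_0$. So it is nonnegative and vanishes at each $\tilde v_i$.

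Weights do not change when a valuation $\tilde v$ of $K(\widetilde X)$ extending $v_K$ is restricted to a valuation $v$ of $K(X)$. Indeed, $\cO_{\tilde v}$ is a localization of a finite \'etale $\cO_v$-algebra. So the two rings have the same value group, and $\Omega_{\cO_v/R}$ generates $\Omega_{\cO_{\tilde v}/R}$. The forms $\dlog f$ for $f\in K(X)^\times$ therefore generate the same $\cO_{\tilde v}$-module as those for $f\in K(\widetilde X)^\times$. It follows that the $\tilde v_i$ restrict to points of $\Sk(X,B)$. Up to constants, they induce the norms $\nu_i$ on $V$.
\medskip

\emph{Step 3: We obtain a contradiction.}
If $V$ had a valuatively independent basis, then the modules
\[
W_i:=\{a\in V\mid\nu_0(a)\geq0,\ \nu_i(a)>0\}=\{a\in V\cap M\mid a_i\in\fm\Lambda\}
\]
would satisfy \eqref{e:dist}. Let $\epsilon:\Lambda\to\kappa$ be the $R$-algebra map with $\epsilon(\zeta)=1$. On $V\cap M$ we have $\epsilon(a_1)+\epsilon(a_2)+\epsilon(a_3)=0$. Hence $\epsilon(a_1)=0$ on the right side of \eqref{e:dist}. However,
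\[
(0,1,-1,0)=(0,0,-1,1)+(0,1,0,-1)
\]
lies in the left side and has $\epsilon(a_1)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iff}]
Combine Theorem \ref{t:main} with Propositions \ref{p:nonhensel} and \ref{p:charp}.
\end{proof}

\subsection{Affine bundles}
Let $Z$ be a smooth projective variety over an algebraically closed field $\Bbbk$, let $\cN$ be a line bundle, and let $0\neq\xi\in H^1(Z,\cN)$. For $r\geq1$, let
\[
0\to\cN\to\cE_r\to\cO_Z^{\oplus r}\to0
\]
be the extension with class $(\xi,\ldots,\xi)$. The bundle $P_r:=\Proj_Z\Sym\cE_r$ contains the divisor $H_r:=Z\times\bP^{r-1}$, whose complement parametrizes the splittings of the extension.

Let $Q:=P_1\times_ZP_1\times_ZP_1$, let $E_1,E_2,E_3$ be the three pullbacks of $H_1$, and let $E$ be their sum. Then
\begin{equation}\label{e:antican}
-(K_Q+E)\sim\cO(1,1,1)-K_Z.
\end{equation}
Moreover, $Q\setminus E\cong P_3\setminus H_3$. Locally over $Z$, the resulting map $Q\dashrightarrow P_3$ is the standard map $(\bP^1)^3\dashrightarrow\bP^3$.

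\begin{exa}\label{e:nef}
Let $Z$ be a complex elliptic curve and $\cN=\cO_Z$. Then $(Q,E)$ is snc, and $-(K_Q+E)\sim E$ is nef. The space $H^0(Q,E)=H^0(Z,\cE_1^{\otimes3})$ has dimension three, since $\cE_1^{\otimes3}$ is a sum of indecomposable unipotent bundles of ranks $4,2,2$ \cite{Ati57}. It is spanned by $1$, $y_1-y_2$, and $y_2-y_3$, where the $y_i$ are the fiber coordinates, defined up to a common translation. The sections with no pole along $E_i$ form a plane $W_i$. These three planes are distinct and share a line, so \eqref{e:dist} fails. Thus no basis is orthogonal for the three lc places $\ord_{E_i}$.
\end{exa}

\begin{proof}[Proof of Theorem \ref{t:ample}]
By \cite[Theorem 2.1]{Tot19}, there is a smooth Fano variety $Z$ over $\Bbbk$ with an ample line bundle $\cN$ such that $H^1(Z,\cN)\neq0$. We apply the construction above to a nonzero class.
\medskip

\emph{Step 1: We construct a semiample example over $\Bbbk$.}
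The bundle $\cO(1,1,1)$ is nef and ample over $Z$, so the divisor \eqref{e:antican} is ample. By Bertini's theorem, there is an lc CY pair $(Q,B_Q)$ with snc support and $B_Q\geq E$. The only divisor of $P_3$ that is exceptional over $Q$ is $H_3$. It is the lc place obtained by blowing up $E_1\cap E_2\cap E_3$. Hence the crepant transform $(P_3,B_3)$ is an lc CY pair.

Let $L_3:=\cO_{P_3}(1)$. By Serre vanishing, an iterate of Frobenius splits $\cE_3$. So $L_3$ becomes big and semiample on a finite cover of $P_3$, and is therefore big and semiample. The image of $H^0(P_3,L_3)$ in $H^0(H_3,L_3)=\Bbbk^3$ is the plane $a_1+a_2+a_3=0$. The center of $E_i$ on $P_3$ is the product of $Z$ with the $i$-th coordinate point of $\bP^2$. Thus the subspace $W_i\subset H^0(P_3,L_3)$ of sections vanishing on this center is the preimage of the line $a_i=0$. These three subspaces violate \eqref{e:dist}.
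\medskip

\emph{Step 2: We take a cone.}
Let $X':=\Proj_{P_3}\Sym(\cO\oplus L_3)$. Equip it with the pullback of $B_3$ plus the two natural sections. This is an lc CY pair. The bundle $L':=\cO_{X'}(1)$ is big and semiample, and
\[
V_m:=H^0(X',L'^{\otimes m})=\bigoplus_{j=0}^mH^0(P_3,L_3^{\otimes j}).
\]
The pair has lc places $h_0,\ldots,h_3$ whose values on $f=\sum f_j\in V_m$ are
\[
h_0(f)=\min\{j\mid f_j\neq0\},\qquad h_i(f)=\min_j\ord_{E_i}(f_j)\quad(i=1,2,3).
\]
Here sections are evaluated in local trivializations. For $m\geq1$, the image of $\{h_0\geq1,\ h_i>0\}$ in $\{h_0\geq1\}/\{h_0\geq2\}=H^0(P_3,L_3)$ is $W_i$. By Step 1, no basis of $V_m$ is orthogonal for all of $h_0,\ldots,h_3$.

Let $X'\to X$ be the birational contraction defined by $L'$, and let $B$ be the pushforward of the boundary. Then $(X,B)$ is a crepant lc CY pair, and some power of $L'$ descends to an ample line bundle $L$ on $X$.
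\medskip

\emph{Step 3: We extend scalars to $K=\Bbbk(\!(t)\!)$.}
Resolve $Q\dashrightarrow P_3$ by blowing up strata of $E$ and of its total transforms, and pull back the $\bP^1$-bundle $X'$. This gives a log resolution on which the $h_i$ are divisors of coefficient one. On it, $\omega$ is locally a regular multiple of a power of $\dlog z$, for logarithmic coordinates $z$. So the weight is nonnegative over $K$. For $\varepsilon\geq0$, the Gauss extension $v_{\varepsilon,i}$ of $\varepsilon h_i$ is $z$-stable and has weight zero. Hence it lies in the skeleton. On $V_m\otimes_\Bbbk K$, it is given by
\[
v_{\varepsilon,i}\Big(\sum_jt^js_j\Big)=\min_j\big(j+\varepsilon h_i(s_j)\big).
\]

Suppose that $V_m\otimes_\Bbbk K$ has a valuatively independent basis. Scale its elements to have value zero for $\varepsilon=0$. Their reductions modulo $t$ then form a basis of $V_m$. If $s$ is a nonzero $\Bbbk$-linear combination of the basis elements, with reduction $\bar s$, then $v_{\varepsilon,i}(s)=\varepsilon h_i(\bar s)$ for small $\varepsilon>0$. So the reduced basis is orthogonal for $h_0,\ldots,h_3$. This contradicts Step 2.
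\end{proof}

\end{document}
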